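\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ain}{a_{\mathrm{in}}}
\newcommand{\aout}{a_{\mathrm{out}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The Strauss conjecture on extremal black holes]{The Strauss conjecture on extremal Kerr and Kerr--Newman black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

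\begin{document}

\begin{abstract}
We prove the existence part of the Strauss conjecture on every extremal Kerr--Newman black hole, extremal Kerr included. For $p>1+\sqrt2$, small compactly supported data for $\square_\g u=F_p(u)$ give a global solution which is bounded up to the event horizon. No symmetry is imposed, and no decay or spectral property of the background is assumed. The main step is a weighted space-time estimate without loss of derivatives. It comes from a pointwise bound for the radial Green function which holds up to the superradiant threshold. The exponent $1+\sqrt2$ cannot be lowered.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the global solvability, for small data, of semilinear wave equations outside an extremal black hole. Let $\g$ be an extremal Kerr--Newman metric, and let $t^*$ be a time function whose level sets cross the future event horizon. We consider
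\begin{equation}\label{main}
\square_\g u=F_p(u),\qquad (u,\pa_{t^*}u)|_{t^*=0}=(u_0,u_1),
\end{equation}
where $u$ is real valued and $F_p\in C^2(\R)$ obeys
\begin{equation}\label{Fp}
|F_p^{(j)}(u)|\lesssim |u|^{p-j},\qquad |u|\le1,\quad j=0,1,2.
\end{equation}
The model cases are $\pm|u|^p$ and $\pm|u|^{p-1}u$. We show that small solutions are global whenever $p>1+\sqrt2$, exactly as in Minkowski space, although the horizon is degenerate and, in the rotating case, superradiant.

\subsection{History and discussion}

John \cite{John} found that $1+\sqrt2$ is the critical power on $\R^{1+3}$. The extension to all dimensions is the conjecture of Strauss \cite{Strauss}; see \cite{GLS,YZ}. On the Schwarzschild exterior, global existence was obtained for radial data and $p>4$ in \cite{DR}, and for $p>3$ without symmetry in \cite{BS}. Lindblad, Metcalfe, Sogge, Tohaneanu and Wang \cite{LMSTW} reached the full range $p>1+\sqrt2$ on Schwarzschild and slowly rotating Kerr. Metcalfe and Wang \cite{MW} then treated asymptotically flat space-times on which uniform energy bounds and weak local energy estimates hold. Linear estimates of this kind are known on all subextremal Kerr black holes \cite{DRSR}. For blow-up on black hole backgrounds, see \cite{LW}.

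These existence results rely on the redshift effect, which disappears at extremality. Aretakis \cite{Ar11,Ar12,Ar15} showed that on extremal Reissner--Nordstr\"om and extremal Kerr, higher transversal derivatives of generic linear waves are unbounded along the horizon. Hence the hypotheses of \cite{MW} fail there. On extremal Kerr, non-axisymmetric modes are subject to a stronger instability \cite{CGZ,Gajic}, and superradiance is no longer separated from trapping.

Boundedness and decay of linear waves were proved on extremal Reissner--Nordstr\"om in \cite{Ar11}, and for axisymmetric waves on extremal Kerr in \cite{Ar12}. Recently Fang, Giorgi and Wan \cite{FGW} treated slowly rotating extremal Kerr--Newman without symmetry. On extremal Kerr itself, Teixeira da Costa \cite{TdC} proved mode stability, with quantitative bounds on compact sets of frequencies that avoid zero and the superradiant threshold. For nonlinearities with the null condition on extremal Reissner--Nordstr\"om, see \cite{AAG,AU}. We know of no earlier proof of the Strauss conjecture on any extremal black hole.

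From \cite{HMSSZ,FW,LMSTW} we take the idea of closing the iteration with radial weights, $L^2$-based angular norms and only two commutations. As in the estimates of Dai, Fang and Wang \cite{DFW}, the exponents in $t$ and $r$ are decoupled. Our norm contains only derivatives tangent to the cylinders $\{r=\mathrm{const}\}$, so it is insensitive to the horizon instabilities. Since \eqref{Fp} leaves little regularity to spare, the linear estimate must lose no derivatives. We derive it from a bound for the radial Green function at all real frequencies. To control superradiance we use the integral transform of \cite{TdC}, which goes back to \cite{Whiting,SR}. We apply it also on the interval between its two singular points, where it gives an explicit bound that persists at the threshold.

\subsection{The space-time}

We normalize the mass to be $1$. The rotation parameter is any $a\in[0,1]$, and the squared charge is $1-a^2$. Thus $a=1$ is extremal Kerr and $a=0$ is extremal Reissner--Nordstr\"om. With $x=r-1>0$ and $\rho^2=r^2+a^2\cos^2\theta$,
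\[
\g=-\frac{x^2}{\rho^2}(dt-a\sin^2\theta\,d\phi)^2+\frac{\sin^2\theta}{\rho^2}\big((r^2+a^2)d\phi-a\,dt\big)^2+\frac{\rho^2}{x^2}dr^2+\rho^2d\theta^2 .
\]
Fix a smooth $0\le\chi_0(r)\le1$ which equals $1$ for $r\le2$ and $0$ for $r\ge3$. Put
\[
t^*=t-\int_r^3\chi_0\Big(\frac{r^2+a^2}{x^2}-1\Big)dr,\qquad \phi^*=\phi-\int_r^3\chi_0\frac{a}{x^2}\,dr .
\]
In the coordinates $(t^*,r,\theta,\phi^*)$ the metric extends smoothly across the future event horizon $\{r=1\}$, and the level sets of $t^*$ are uniformly spacelike. We identify each of them with $\Sigma=\{r\ge1\}\subset\R^3$, and we study \eqref{main} on $[0,\infty)\times\Sigma$.

\subsection{Main results}

We begin with the linear estimate. For a function $f$ on $\R\times S^2$, set
\[
\|f\|_{\ell^pH^2}=\Big(\sum_{n\in\Z}\|f\|^p_{H^2([n,n+1]\times S^2)}\Big)^{1/p}.
\]
We write $u(r)$ for the restriction of $u$ to a cylinder of radius $r$, viewed as a function of $(t^*,\theta,\phi^*)$. We also set
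\[
\Theta_\gamma(x)=x^{-11/24}\quad(0<x\le1),\qquad \Theta_\gamma(x)=x^{-\gamma}\quad(x\ge1).
\]

\begin{thm}\label{T1}
Let $12/5<p\le3$ and $7/12\le\gamma<1-1/p$. Suppose that $F$ vanishes for $t^*<0$ and belongs to $L^2([0,T]\times\Sigma)$ for every $T$. Then the forward solution of $\square_\g u=F$ satisfies
\begin{equation}\label{lin}
\sup_{r\ge1}\,r\|u(r)\|_{\ell^pH^2}\lesssim\int_1^\infty\Theta_\gamma(r-1)\,r^2\,\|F(r)\|_{\ell^1H^2}\,dr .
\end{equation}
\end{thm}

This estimate yields the existence part of the conjecture.

\begin{thm}\label{T2}
Let $0\le a\le1$ and $p>1+\sqrt2$, and assume \eqref{Fp}. For compactly supported data which are small enough in $H^3(\Sigma)\times H^2(\Sigma)$, the problem \eqref{main} has a unique global solution. If the data have size $\ep$, then $|u|\lesssim\ep/r$ on $[0,\infty)\times\Sigma$.
\end{thm}

\begin{remark}
The support of the data may meet the horizon. A precise version, which also gives decay in $t^*$ on each cylinder and on the horizon, is Theorem \ref{T4}.
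\end{remark}

\begin{remark}
For $2\le p<1+\sqrt2$ there are arbitrarily small data for which the solution is not global. We include a short proof in Proposition \ref{blow}, by a standard method, only to show that the exponent is sharp. The endpoint $p=1+\sqrt2$ is not treated here.
\end{remark}

\section{Notations}

We write $X\lesssim Y$ for $X\le CY$, and $X\approx Y$ if both $X\lesssim Y$ and $Y\lesssim X$. Except in Subsections \ref{s:rep} and \ref{s:blow}, constants do not depend on the frequencies $\om,m,\la$ introduced below.

First we recall the local theory. Extend $\g$ to a stationary metric on $\R^{1+3}$ with uniformly spacelike slices. No future directed causal curve enters $\{r\ge1\}$ from $\{r<1\}$, so solutions on $[0,\infty)\times\Sigma$ do not depend on the extension. For each integer $N\ge1$, solutions of $\square_\g u=F$ obey
\begin{equation}\label{energy}
\|u[T]\|_N\le Ce^{CT}\Big(\|u[0]\|_N+\int_0^T\|F\|_{H^{N-1}(\Sigma)}dt^*\Big),
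\end{equation}
where $\|u[T]\|_N$ is the norm of $(u,\pa_{t^*}u)|_{t^*=T}$ in $H^N(\Sigma)\times H^{N-1}(\Sigma)$. On a fixed cylinder with $r>1$, passing from $(t^*,\phi^*)$ to $(t,\phi)$ is a translation and a rotation. The two resulting $\ell^pH^2$ norms are therefore uniformly equivalent.

Next we separate variables. One has
\[
\rho^2\square_\g=\pa_xx^2\pa_x-x^{-2}\big((r^2+a^2)\pa_t+a\pa_\phi\big)^2+\Delta_{S^2}+2a\pa_t\pa_\phi+a^2\sin^2\theta\,\pa_t^2 .
\]
Let $\hat f(\om)=\int e^{i\om t}f\,dt$, and let $L^2_m\subset L^2(S^2)$ be the subspace on which $\pa_\phi=im$. On this subspace $\rho^2\square_\g$ becomes
\[
P(\om)=\pa_xx^2\pa_x+A^2-\Lambda(\om),\qquad \Lambda(\om)=-\Delta_{S^2}-2am\om+a^2\om^2\sin^2\theta,
\]
where
\[
A=\om x+q+\frac kx,\qquad q=2\om,\qquad k=(1+a^2)\om-am .
\]
A real frequency is superradiant when $\om k<0$, and the threshold is $k=0$. For real $\om$ we put
\[
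\kappa=\min\{1,|\om|,|k|\},\qquad L=1+\ln(1/\kappa).
\]

An eigenvalue $\la$ of $\Lambda(\om)$ leads to the radial equation
\begin{equation}\label{rad}
(x^2R')'+(A^2-\la)R=0 .
\end{equation}
Let $Y(z)$ be the solution of $(z^2Y')'+((z+q+\om k/z)^2-\la)Y=0$ with $Y=e^{iz}z^{-1+iq}(1+O(1/z))$ as $z\to\infty$. By the standard theory of irregular singular points \cite[Chapter 7]{Olver}, this expansion holds, and may be differentiated, in closed subsectors of $-\pi<\arg z<2\pi$. Moreover $Y$ is holomorphic in $\ln z$ and in the parameters $q,\om k,\la$. For $\Im\om\ge0$ and $\om k\ne0$, take $\arg\om,\arg k\in[0,\pi]$ and set
\begin{equation}\label{jost}
R_\infty(x)=\om^{1-iq}Y(\om x),\qquad R_H(x)=k^{1-iq}x^{-1}Y(k/x).
\end{equation}
Both functions solve \eqref{rad}. We have $R_\infty\sim e^{i\om x}x^{-1+iq}$ as $x\to\infty$, and $R_H\sim e^{ik/x}x^{-iq}$ as $x\to0$. Finally, with $x_<=\min(x,x')$ and $x_>=\max(x,x')$, the Wronskian and the Green function are
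\[
\cW=x^2(R_HR_\infty'-R_H'R_\infty),\qquad \cG(x,x';\om,\la)=\cW^{-1}R_H(x_<)R_\infty(x_>).
\]

\section{Proof of Theorem \ref{T1}}

We first state the ingredients and deduce the theorem from them. Their proofs occupy the subsections that follow.

Let $\om$ be real, $\om k\ne0$, and let $\la$ be an eigenvalue of $\Lambda(\om)$ on $L^2_m$. Complex conjugation reverses the signs of $\om$ and $m$, so we may assume $\om>0$. Since
\[
\Lambda(\om)=-\frac1{\sin\theta}\pa_\theta\sin\theta\,\pa_\theta+\Big(\frac m{\sin\theta}-a\om\sin\theta\Big)^2,
\]
we have $\la\ge0$ and $\sqrt\la\ge|m|-a\om$. Put $\mu=(\la+1/4)^{1/2}\ge1/2$. If $k<0$, then $m>0$, $a\om\le m/2$ and $q,|k|\le m$. Consequently
\begin{equation}\label{range}
|k|\le\mu+3\om\ \text{ always},\qquad q\le2\mu\ \text{ and }\ |k|\le2\mu\ \text{ if }k<0 .
\end{equation}

With $x=e^s$ and $w=x^{1/2}R$, equation \eqref{rad} reads
\[
w''+Vw=0,\qquad V=A^2-\mu^2 .
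\]
Primes on $w$, $V$ and $A$ always denote $s$-derivatives. Let $w_+=(x/\om)^{1/2}R_\infty$. Let $w_-=(x/|k|)^{1/2}R_H$ if $k>0$, and $w_-=(x/|k|)^{1/2}\overline{R_H}$ if $k<0$. Then $\Im(w_\pm'\overline{w_\pm})=\pm1$. Writing $w_-$ in terms of $w_+$ and $\overline{w_+}$, we see that $W=w_-w_+'-w_-'w_+$ satisfies $|W|\ge2$. Define
\[
G(s,s')=W^{-1}w_-(s_<)w_+(s_>),\qquad \nu(s)=1+\sum_{j=0}^4|V^{(j)}(s)|^{\frac1{j+2}} .
\]

\begin{lemma}\label{LG}
We have $|G(s,s')|\lesssim L^3\,\nu(s)^{-1/2}\nu(s')^{-1/2}$.
\end{lemma}

If $k>0$, then $\cG=(xx')^{-1/2}G$ and $|\cW|=\sqrt{\om k}\,|W|$. If $k<0$, then $G$ has the wrong behavior at the horizon, and we write
\[
R_H=\ain\overline{R_\infty}+\aout R_\infty .
\]
Computing fluxes and Wronskians gives $\om(|\aout|^2-|\ain|^2)=|k|$, $\cW=2i\om\ain$ and $|W|^2=4\om|\aout|^2/|k|$. Hence, for $k<0$,
\begin{equation}\label{ratio}
\Big|\frac{\ain}{\aout}\Big|^2=1-\frac4{|W|^2},\qquad |\cG|=\Big|\frac{\aout}{\ain}\Big|\frac{|G|}{\sqrt{xx'}},\qquad |\cW|\ge 2\sqrt{\om|k|}\,\Big|\frac{\ain}{\aout}\Big| .
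\end{equation}
The next lemma bounds the superradiant amplification.

\begin{lemma}\label{LS}
There is an absolute constant $C$ such that $|\aout|\lesssim L^C|\ain|$ whenever $k<0$.
\end{lemma}

We also need two lower bounds for $\nu$, with opposite powers of $\mu$.

\begin{lemma}\label{Lnu}
For $7/12\le\gamma\le2/3$,
\begin{equation}\label{nu}
\nu\gtrsim\mu^{-1/3}\kappa\,(x+x^{-1}),\qquad \nu\gtrsim\mu^{1/3}\kappa^{2\gamma-1}x^{-1}\Theta_\gamma(x)^{-2}.
\end{equation}
\end{lemma}

Use the first bound at $s$ and the second at $s'$. The powers of $\mu$ cancel, and the three lemmas give the following result.

\begin{prop}\label{PG}
Let $7/12\le\gamma\le2/3$. For real $\om$ with $\om k\ne0$ and every eigenvalue $\la$ of $\Lambda(\om)$,
\[
|\cW|\gtrsim L^{-C}\kappa,\qquad |\cG(x,x';\om,\la)|\lesssim L^C\kappa^{-\gamma}(1+x)^{-1}\Theta_\gamma(x').
\]
\end{prop}

It must still be shown that $\cG$ represents the forward solution.

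\begin{lemma}\label{Lrep}
Let $F\in C_c^\infty(\{r>1\})$ satisfy $\pa_\phi F=imF$, and let $f=\rho^2F$. The forward solution of $\square_\g u=F$ is $u=\frac1{2\pi}\int_\R e^{-i\om t}\tilde u(\om)\,d\om$, where
\[
\tilde u(\om,x)=\int_0^\infty\cG\big(x,x';\om,\Lambda(\om)\big)\hat f(\om,x')\,dx'
\]
is defined by the spectral theorem.
\end{lemma}

The last ingredient absorbs the singular factor $\kappa^{-\gamma}$. Let
\[
\|\varphi\|_\cH=\|(1+\om^2-\Delta_{S^2})\varphi\|_{L^2(\R_\om\times S^2)},
\]
and regard $\kappa=\kappa(\om,m)$ as a multiplier.

\begin{lemma}\label{Lemb}
Let $2<p<\infty$, $0\le\alpha<1/2$ and $0\le\alpha'<1/2-1/p$. Then
\[
\|\kappa^{-\alpha}\hat f\|_\cH\lesssim\|f\|_{\ell^1H^2},\qquad \|f\|_{\ell^pH^2}\lesssim\|\kappa^{\alpha'}\hat f\|_\cH .
\]
\end{lemma}

We can now prove \eqref{lin}. Suppose first that $F\in C_c^\infty(\{r>1\})$ has finitely many azimuthal modes. For real $\om$,
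\[
\|(\Lambda(\om)+\Delta_{S^2})\varphi\|_{L^2(S^2)}\le\tfrac12\|\Delta_{S^2}\varphi\|_{L^2(S^2)}+3\om^2\|\varphi\|_{L^2(S^2)} .
\]
So $\|\varphi\|_\cH\approx\|\Lambda(\om)\varphi\|_{L^2}+\|(1+\om^2)\varphi\|_{L^2}$, and both operators on the right commute with $\cG(x,x';\om,\Lambda(\om))$. Since $\gamma<1-1/p$, we can choose $\alpha,\alpha'$ as in Lemma \ref{Lemb} with $\alpha+\alpha'>\gamma$. Then $L^C\kappa^{-\gamma}\lesssim\kappa^{-\alpha-\alpha'}$. By Proposition \ref{PG}, Lemmas \ref{Lrep} and \ref{Lemb}, and Minkowski's inequality,
\[
r\|u(r)\|_{\ell^pH^2}\lesssim\int_0^\infty\Theta_\gamma(x')\|\kappa^{-\alpha}\hat f(x')\|_\cH\,dx'\lesssim\int_0^\infty\Theta_\gamma(x')\|f(x')\|_{\ell^1H^2}\,dx'
\]
for $r>1$. This is \eqref{lin}; the case $r=1$ follows by continuity and lower semicontinuity of the norm.

A general $F$ for which the right side of \eqref{lin} is finite can be approximated by such functions, supported in $t^*\ge-1$, both in that norm and in every $L^2([-1,T]\times\Sigma)$. By \eqref{energy} the solutions converge in $H^1_{\rm loc}$ up to the horizon. Their traces on each cylinder then converge in $L^2_{\rm loc}$, and \eqref{lin} passes to the limit.

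\subsection{Proof of Lemma \ref{LG}}\label{s:G}

The potential $V$ lies in the span of $e^{js}$, $|j|\le2$. We use three consequences of this.

\begin{enumerate}
\item[(a)] If $|I|\le1$ and $s\in I$, then $\sum_{j=0}^4|I|^j|V^{(j)}(s)|\approx\sup_I|V|\approx|I|^{-1}\int_I|V|$.
\item[(b)] If $|s-s'|\le K/\nu(s)$, then $\nu(s')\approx_K\nu(s)$.
\item[(c)] If $\nu(s)\le K$, then $|s|\lesssim_KL$.
\end{enumerate}

For (a), rescale $I$ to unit length. The rescaled $V$ solves $\prod_{|j|\le2}(\pa-j|I|)V=0$, and the solution spaces form a compact family of five-dimensional spaces as $|I|$ ranges over $[0,1]$. For (b), note that $V^{(5)}=5V'''-4V'$. Thus the vector $(\nu(s)^{-j-2}V^{(j)})_{j\le4}$ solves a linear system with coefficients $O(\nu(s))$, which gives $\nu(s')\lesssim\nu(s)$. If $\nu(s')\le\nu(s)$, the roles of $s$ and $s'$ can be exchanged. For (c), the terms $\om^2e^{2s}$ and $k^2e^{-2s}$ of $V$ are fixed linear combinations of the $V^{(j)}(s)$.

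If $k>0$ then $A$ is positive and convex, and if $k<0$ it is increasing. In both cases $V$ first decreases and then increases, and it tends to $+\infty$ at both ends. Let $[b_-,b_+]=\{V\le0\}$ if this set is not empty. Otherwise let $b_-=b_+$ be the minimum point of $V$.

\emph{Step 1: outside the barrier.} We claim that
\begin{equation}\label{out}
\nu|w_\pm|^2\lesssim L^2,\qquad |w_\pm'|^2\lesssim\nu\qquad\text{for }\pm(s-b_\pm)\ge0 .
\end{equation}
The two cases are symmetric, so let $w=w_+$ and $b=b_+$. Put $d(s)=\min(1,s-b)$. By (a) on $[s-d,s]$, there is $C_0\ge1$ with $|V^{(j)}|\le C_0d^{-j}V$ for $s>b$. Let $s_1>b$ be the point where the increasing function $dV^{1/2}$ equals $C_0$.

On $[s_1,\infty)$ we have $\nu\approx V^{1/2}$, and $\eta=V'V^{-3/2}$ takes values in $[0,1]$. The function $\eta'$ has at most eight zeros, since $2VV''-3V'^2$ lies in the span of $e^{js}$, $|j|\le4$. Thus $\int_{s_1}^\infty|\eta'|\le9$. The quantity
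\[
Q=V^{1/2}|w|^2+V^{-1/2}|w'|^2+\tfrac12\eta\Re(w'\bar w)
\]
is comparable to the sum of its first two terms and tends to $2$ at infinity. It satisfies $Q'=\frac12\eta'\Re(w'\bar w)$, so $|Q'|\le|\eta'|Q$. Hence $Q\approx1$, which gives \eqref{out} on $[s_1,\infty)$.

On $[b,s_1]$ the energy $|w'|^2+V|w|^2$ is nondecreasing. With $V_1=V(s_1)$, it follows that
\[
|w'|\lesssim V_1^{1/4},\qquad |w|\lesssim V_1^{-1/4}\big(1+(s_1-b)V_1^{1/2}\big)\qquad\text{on }[b,s_1].
\]
If $s_1-b\le1$, then $(s_1-b)V_1^{1/2}=C_0$, and $\nu\approx V_1^{1/2}$ on $[b,s_1]$ by (b). If $s_1-b>1$, then $V_1=C_0^2$. In that case $\nu\approx1$ on $[b,s_1]$ by (a), and $s_1-b\lesssim L$ by (c). Either way \eqref{out} holds.

\emph{Step 2: the flux identity.} Fix $s'$ and let $w=G(\cdot,s')$. Then $w=c_\pm w_\pm$ for $\pm(s-s')\ge0$, with $c_\pm=w_\mp(s')/W$, and $w'$ jumps by $1$ at $s'$. The jump of $\Im(w'\bar w)$ gives
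\begin{equation}\label{flux}
|c_+|^2+|c_-|^2\le|G(s',s')| .
\end{equation}
As $G(s',s')=c_\pm w_\pm(s')$, we obtain $|G(s',s')|\le|w_\pm(s')|^2$. By \eqref{out}, this yields $|G(s',s')|\lesssim L^2/\nu(s')$ for $s'\notin(b_-,b_+)$.

\emph{Step 3: inside the barrier.} Let $s'\in(b_-,b_+)$. Multiply the equation for $w$ by $\bar w$ and integrate over $[b_-,b_+]$. By \eqref{out} and \eqref{flux},
\[
E:=\int_{b_-}^{b_+}\big(|w'|^2+|V||w|^2\big)ds+\nu(b_+)|w(b_+)|^2\lesssim L^2|G(s',s')| .
\]
We claim that $\nu(s)|w(s)|^2\lesssim LE$ on $[b_-,b_+]$.

Suppose that $\nu(s)\ge2$, and let $I=[s,s+1/\nu(s)]$. If $b_+\in I$, then (b) and the Cauchy--Schwarz inequality give $\nu(s)|w(s)|^2\lesssim E$. Otherwise $I\subset[b_-,b_+]$, and $\int_I|V|\gtrsim\nu(s)$ by (a). The same bound then follows from
\[
|w(s)|^2\le2\Big(\int_I|V|\Big)^{-1}\int_I|V||w|^2+2|I|\int_I|w'|^2 .
\]
If $\nu(s)<2$, move to the right until either $\nu=2$ or $b_+$ is reached. At that point $|w|^2\lesssim E$, and the distance covered is $O(L)$ by (c). The claim follows from the Cauchy--Schwarz inequality.

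Thus $\nu(s)|G(s,s')|^2\lesssim L^3|G(s',s')|$. Taking $s=s'$ gives $|G(s',s')|\lesssim L^3/\nu(s')$, which is now known for every $s'\in\R$. It also proves the lemma when both points lie in $(b_-,b_+)$.

Since $G$ is symmetric, it remains to consider $s\ge\max(s',b_+)$ and $s\le\min(s',b_-)$. There \eqref{flux} gives $|G(s,s')|\le|G(s',s')|^{1/2}|w_\pm(s)|$, with the respective sign, and \eqref{out} completes the proof.

\subsection{Proof of Lemma \ref{LS}}\label{s:S}

\emph{Step 1: the transformed equation.} This computation is valid for complex frequencies too. If $R$ solves \eqref{rad}, then $f=e^{i\om x+ik/x}x^{-iq}R$ solves
\[
(x^2f')'+2i(-\om x^2+qx+k)f'+(-2i\om x+iq+4\om qx+4\om k-\la)f=0 .
\]
Let $g(y)=\int e^{-2i\om yx}f(x)\,dx$, taken along a path from $0$ to $\infty$ for which integration by parts produces no boundary terms. Then
\[
(y(y-1)g')'-2iq(y-1)g'+\big(4\om k(1-y)-iq-\la\big)g=0 .
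\]
For real $y\ne0,1$, the function $v=|y|^{-iq}g$ therefore satisfies
\begin{equation}\label{tr}
(y(y-1)v')'+\Big(q^2\frac{y-1}y+4\om k(1-y)-\la\Big)v=0 .
\end{equation}

\emph{Step 2: an explicit bound.} Let $\om>0>k$ and $R=R_H$. We show that
\begin{equation}\label{amp}
|\aout|^2\le2\pi q\coth(2\pi q)\,\frac{q^2+2\om|k|+\la}{q^2}\,|\ain|^2 .
\end{equation}
In the sector $0\le\arg x\le\pi/2$ we have $f\sim e^{2ik/x}x^{-2iq}$ as $x\to0$, and
\begin{equation}\label{fexp}
f=\ain x^{-1-2iq}+\aout e^{2i\om x}x^{-1}+O(|x|^{-2}),\qquad x\to\infty .
\end{equation}
In particular $f$ vanishes to infinite order at $0$ along $i\R_+$. For $\Im y<0$, define $g$ using the path that runs from $0$ to $i$ along the imaginary axis, then to $1$ along the unit circle, and then along $[1,\infty)$. By its differential equation, $g$ continues analytically to the real points $y\ne0,1$.

When $\Re y<0$, the path can be rotated onto $i\R_+$. So $g$ and $g'$ decrease rapidly as $y\to-\infty$. Integrating the two leading terms of \eqref{fexp} over $[1,\infty)$, we find a constant $c$ such that
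\begin{align*}
g(y)&=\ain\Gamma(-2iq)(2i\om y)^{2iq}+c+o(1), && y\to0^\pm,\\
g(y)&=-\aout\ln|1-y|+O(1), && y\to1^- .
\end{align*}
Here $\arg(2i\om y)=\pm\pi/2$ for $\pm y>0$. Thus $v=\alpha_\pm|y|^{iq}+c|y|^{-iq}+o(1)$ as $y\to0^\pm$, with
\[
|\alpha_\pm|^2=|\ain|^2|\Gamma(2iq)|^2e^{\mp2\pi q}=\frac{\pi e^{\mp2\pi q}}{2q\sinh(2\pi q)}|\ain|^2 .
\]
The points $0$ and $1$ are regular singular points of \eqref{tr}, with exponents $\pm iq$ and $0,0$. Hence these expansions also determine the leading behavior of $v'$.

The coefficients of \eqref{tr} are real, so $y(y-1)\Im(v'\bar v)$ is constant on $(-\infty,0)$. It vanishes at $-\infty$, and therefore $|c|=|\alpha_-|$. On $(0,1)$, put $\tau=\ln(y/(1-y))$. Then
\[
v_{\tau\tau}+Uv=0,\qquad U=(1-y)^2U_0,\qquad U_0=q^2+4\om|k|y+\frac{\la y}{1-y}.
\]
The energy $\mathcal E=|v_\tau|^2+U|v|^2$ has the limits
\[
\mathcal E(-\infty)=2q^2(|\alpha_+|^2+|\alpha_-|^2)=2\pi q\coth(2\pi q)|\ain|^2,\qquad \mathcal E(+\infty)=|\aout|^2 .
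\]
Now $\mathcal E_\tau=U_\tau|v|^2$. Since $U_0$ is increasing and $1-y$ is decreasing, $\mathcal E/U_0$ is nonincreasing. For $y\ge1/2$ the function $U$ is decreasing, so $\mathcal E$ itself is nonincreasing there. Using the first fact for $y\le1/2$ and the second for $y\ge1/2$, we obtain \eqref{amp}.

\emph{Step 3: thick barriers.} Let $J=\{s:|A|\le\mu/2\}\subset[b_-,b_+]$, and let $l$ be its length. By \eqref{range}, on $J$ we have $A'^2=(A-q)^2+4\om|k|\le25\mu^2$, so $l\ge1/5$. If $\om\le1/32$, then $J$ contains $\{4\le x\le1/(8\om)\}$. Thus
\begin{equation}\label{len}
l\ge\max\Big\{\frac15,\ \ln\frac1{32\om}\Big\}.
\end{equation}
The unit flux implies $|w_\pm||w_\pm'|\ge1$. By \eqref{out}, $|w_-(b_-)|\gtrsim\nu(b_-)^{-1/2}$. Lemma \ref{LG}, applied to $G(b_-,s)$, then gives $|w_+|\lesssim L^3|W|$ on $J$.

On the other hand, $Z=|w_+|^2$ satisfies
\[
Z''=2|w_+'|^2-2VZ\ge\frac2Z+\frac32\mu^2Z\ge\mu^2\Big(Z+\frac2\mu\Big)\qquad\text{on }J .
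\]
Comparison with $\cosh$ about the midpoint of $J$ shows that
\[
\sup_JZ\ge\frac2\mu\big(\cosh(\mu l/2)-1\big)\gtrsim e^{\mu l/4},
\]
where we used $l\ge1/5$ and $\mu\ge1/2$. Therefore $e^{\mu l/4}\lesssim L^6|W|^2$.

If $|W|\ge4$, the lemma follows from \eqref{ratio}. If $|W|<4$, then $e^{\mu l/4}\lesssim L^6$, and \eqref{len} gives $\mu+1/\om\lesssim L^C$. In this case the lemma follows from \eqref{amp} and \eqref{range}.

\subsection{Proof of Lemma \ref{Lnu}}

Let $h=\om x+|k|/x$ and $z=\kappa(x+1/x)\le h$. Put $\beta=2\gamma-1\in[1/6,1/3]$. The second bound in \eqref{nu} says that
\[
\nu\gtrsim\mu^{1/3}(\kappa x)^\beta\quad(x\ge1),\qquad \nu\gtrsim\mu^{1/3}\kappa^\beta x^{-1/12}\quad(x\le1).
\]
We have $\mu+|A|\approx\mu+q+h$. For $k>0$ this holds because $A=q+h$. For $k<0$ it follows from \eqref{range} and $h^2=(A-q)^2+4\om|k|$.

Suppose that $|A|\notin[\mu/2,2\mu]$. Then $\nu\ge|V|^{1/2}\gtrsim\mu+h$, which implies the first bound. It also gives $\nu\gtrsim\mu^{1/3}z^\sigma$ for $0\le\sigma\le2/3$. Taking $\sigma=\beta$ for $x\ge1$ and $\sigma=1/12$ for $x\le1$, we get the second bound.

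Suppose now that $|A|\in[\mu/2,2\mu]$, so that $q+h\lesssim\mu$. There are two cases.

(i) If $k<0$ or $\om x^2/k\notin[1/2,2]$, then $|A'|\approx h$. So $\nu\gtrsim1+(\mu h)^{1/3}\gtrsim\mu^{-1/3}h$, which gives the first bound.

(ii) Otherwise $k>0$ and $k\approx\om x^2$. Then $V''\ge2AA''=2Ah$, so $\nu\gtrsim(\mu h)^{1/4}$. Moreover $\mu\approx A\approx\om(1+x)$, so \eqref{range} forces $x\lesssim1$. It follows that $z\lesssim1/x$ and $z\le h\lesssim\mu x$, whence $z^2\lesssim\mu$. Therefore $\nu\gtrsim(\mu z)^{1/4}\gtrsim\mu^{-1/8}z$, which gives the first bound.

In both cases $\nu\gtrsim(\mu h)^{1/4}$. If $x\le1$, then $\mu\lesssim q+h\lesssim h/x$. Hence $h\gtrsim(\mu x)^{1/3}(\kappa/x)^{2/3}$, and
\[
\nu\gtrsim\mu^{1/3}\kappa^{1/6}x^{-1/12}\ge\mu^{1/3}\kappa^\beta x^{-1/12}.
\]
If $x\ge1$, then $q\le2h$ and so $h\approx\mu$. In case (i), $\nu\gtrsim\mu^{2/3}\gtrsim\mu^{1/3}z^\beta$. In case (ii), $x\approx1$ and $\nu\gtrsim\mu^{1/2}$. This proves the second bound.

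\subsection{Proof of Lemma \ref{Lrep}}\label{s:rep}

Here $m$ and $F$ are fixed, and constants may depend on them. We call $\om=0$ and $\om=am/(1+a^2)$ the exceptional points.

\emph{Step 1: $\cW\ne0$ if $\Im\om>0$ and $\la$ is an eigenvalue of $\Lambda(\om)$.} For $a=1$ this is a result of \cite{TdC}, and we repeat the argument for general $a$.

If $\cW=0$, then $R_H$ decays exponentially at both ends. Define $f$ and $g$ as in Subsection \ref{s:S}, integrating over $(0,\infty)$. Then $g$ is analytic for $y<1$ and decreases rapidly, with its derivative, as $y\to-\infty$. Also $v$ and $yv'$ are $O(|y|^{\Im q})$ at $y=0$. Multiply \eqref{tr} by $\overline{\om v}$, integrate over $(-\infty,0)$ and take imaginary parts:
\[
\int_{-\infty}^0\Big\{y(y-1)|v'|^2+\Big(4|\om|^2\frac{y-1}y+4(1+a^2)|\om|^2(1-y)-\frac{\Im(\bar\om\la)}{\Im\om}\Big)|v|^2\Big\}dy=0 .
\]
For a normalized eigenfunction $S$ we have
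\[
\frac{\Im(\bar\om\la)}{\Im\om}=a^2|\om|^2\|\sin\theta\,S\|^2-\|\nabla S\|^2\le|\om|^2 .
\]
Hence $v=0$. By uniqueness for the Laplace transform $f=0$, which is a contradiction.

\emph{Step 2: polynomial bounds at an exceptional point $\om_0$.} Let $\zeta=\om-\om_0$. The eigenvalues of $\Lambda(\om_0)$ on $L_m^2$ are simple. Each of them continues to a holomorphic branch $\la(\om)$ for $|\zeta|\le\epsilon$, with $\epsilon<1$ small. We claim that for $x,x'$ in a compact subset of $(0,\infty)$,
\begin{equation}\label{poly}
|\cG(x,x';\om,\la(\om))|\lesssim|\zeta|^{-C},\qquad \Im\zeta\ge0,\quad 0<|\zeta|\le\epsilon .
\end{equation}

By \eqref{jost}, the functions $R_H,R_\infty$ continue holomorphically to
\[
D=\{0<|\zeta|<2\epsilon,\ -\pi/2<\arg\zeta<3\pi/2\},
\]
after decreasing $\epsilon$. The parameters of $Y$ stay bounded. As an equation in $\ln z$, the equation for $Y$ has bounded coefficients in the region $|\om k|\lesssim|z|\lesssim1$. Gronwall's inequality, started from $|z|=1$, shows that $R_H,R_\infty$ and their derivatives are $O(|\zeta|^{-C})$ in $D$.

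Choose $N$ and $c_0>0$ so that $\Psi=c_0\zeta^N\cW$ satisfies $|\Psi|\le1$ in $D$. By Step 1 and Proposition \ref{PG}, the function $H=-\ln|\Psi|$ is nonnegative and harmonic in the upper half-disc of radius $\epsilon$. It is continuous up to the boundary except at $0$, and its boundary values are at most $C+C\ln(1/|\zeta|)$. By the Herglotz representation,
\[
H=H_0+c_1\Im\big(-\zeta^{-1}-\epsilon^{-2}\zeta\big),\qquad c_1\ge0,
\]
where $H_0$ is the Poisson integral of the boundary values. Thus $0\le H_0\le C+C\ln(1/|\zeta|)$.

Suppose that $c_1>0$. Then $\xi\mapsto\Psi(i\xi^{-2})$ is bounded and holomorphic in the half-plane $\Re\xi>\epsilon^{-1/2}$, and it is $O(e^{-c_1\xi^2})$ on the real axis. Such a function vanishes identically, which is impossible. So $c_1=0$ and $|\cW|\gtrsim|\zeta|^{C}$, and \eqref{poly} follows.

\emph{Step 3: large frequencies.} Let
\[
\Xi=x^{-2}(r^2+a^2)^2-a^2\sin^2\theta\ge r^4/x^2\ge\max(1,x^{-2}).
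\]
Let $v$ take values in $L_m^2$ and decay exponentially, with its derivatives, at $x=0$ and $x=\infty$. In $L^2((0,\infty)\times S^2)$, integration by parts gives
\[
\Im\big(\bar\om\langle P(\om)v,v\rangle\big)=\Im\om\int\Big\{x^2|\pa_xv|^2+|\nabla_{S^2}v|^2+\Big(|\om|^2\Xi-\frac{a^2m^2}{x^2}\Big)|v|^2\Big\}.
\]
Therefore
\begin{equation}\label{large}
\|v\|_{L^2}\le\frac2{\Im\om}\|P(\om)v\|_{L^2},\qquad \Im\om>0,\quad|\om|\ge2|m|+1 .
\end{equation}

By \eqref{energy}, $u$ and its derivatives of order at most two, in the regular coordinates, grow at most exponentially in $t^*$. We also have finite speed of propagation, and $t-t^*\gtrsim1/x$ near the horizon. So we can fix $C_1\ge2|m|+1$ such that, on the line $\Im\om=C_1$, the transform $\hat u(\om)$ exists, has the decay required in \eqref{large}, and solves $P(\om)\hat u=\hat f$.

\emph{Step 4: shifting the contour.} Let $B\ge C_1$ and $\mathcal Q=[-B,B]+i[0,C_1]$. For $\om$ near $\mathcal Q$, the operator $\Lambda(\om)$ is a uniformly bounded perturbation of $-\Delta_{S^2}$. The circle $|\la|=N^2$ has distance $N$ from the spectrum of $-\Delta_{S^2}$. For large $N$, the Riesz projection $\Pi_N(\om)$ of $\Lambda(\om)$ for this circle is thus holomorphic near $\mathcal Q$ and has finite rank. The resolvent identity gives $\|\Pi_N(\om)-\Pi_N(0)\|=O_B(1/N)$. In particular $\|\Pi_N\|\le2$ for large $N$, and $\Pi_N\to I$ strongly.

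Using the holomorphic functional calculus on the range of $\Pi_N(\om)$, define
\[
u_N(\om,x)=\int_0^\infty\cG\big(x,x';\om,\Lambda(\om)\big)\Pi_N(\om)\hat f(\om,x')\,dx' .
\]
By Step 1 and Proposition \ref{PG}, this is holomorphic near every non-exceptional point of $\mathcal Q$. It solves $P(\om)u_N=\Pi_N\hat f$, and it decays exponentially at both ends when $\Im\om>0$.

Fix $\psi\in C_c^\infty((0,\infty)\times S^2)$. Near an exceptional point, $\langle u_N,\psi\rangle$ is $O(|\zeta|^{-C})$ by \eqref{poly}, and it is $O(|\zeta|^{-2/3})$ for real $\zeta$ by Proposition \ref{PG}. By the Phragm\'en--Lindel\"of principle it is $O(|\zeta|^{-2/3})$ in the half-disc. Cauchy's theorem therefore applies:
\[
\int_{\pa\mathcal Q}\Big(1-\frac{\om^2}{B^2}\Big)e^{-i\om t}\langle u_N(\om),\psi\rangle\,d\om=0 .
\]

On the vertical sides $|1-\om^2/B^2|\lesssim\Im\om/B$. By \eqref{large} their contribution is $O(1/B)$, uniformly in large $N$. On the top side $u_N\to\hat u$ as $N\to\infty$, by \eqref{large} applied to $u_N-\hat u$. On the bottom side the $\Pi_N$ are orthogonal spectral projections, and $u_N\to\tilde u$, dominated by means of Proposition \ref{PG}. Since $\hat f$ decreases rapidly in horizontal strips, we may let $N\to\infty$ and then $B\to\infty$. This gives
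\[
\int_\R e^{-i\om t}\langle\tilde u,\psi\rangle\,d\om=\int_{\Im\om=C_1}e^{-i\om t}\langle\hat u,\psi\rangle\,d\om=2\pi\langle u(t),\psi\rangle .
\]
The two sides of the formula in Lemma \ref{Lrep} are continuous in $x$, so the lemma follows.

\subsection{Proof of Lemma \ref{Lemb}}

Let $\varphi$ be a function on $\R\times S^2$. The Hausdorff--Young inequality for Hilbert space valued functions and H\"older's inequality give
\[
\big\||\om|^{-\alpha}\hat\varphi\big\|_{L^2(|\om|\le1)}\lesssim\|\varphi\|_{L^1_tL^2},\qquad
\|\varphi\|_{L^p_tL^2}\lesssim\big\||\om|^{\alpha'}\hat\varphi\big\|_{L^2},
\]
the second one when $\hat\varphi$ is supported in $|\om|\le1$. The co-rotation $\varphi\mapsto\varphi(t,\theta,\phi+at/(1+a^2))$ preserves every $L^b_tL^2(S^2)$ norm, and it turns the multiplier $k$ into $(1+a^2)\om$. Hence both inequalities also hold with $k$ in place of $\om$.

Split the set of $(\om,m)$ into three disjoint parts, on which $\kappa$ equals $1$, $|\om|$ and $|k|$. On the first part use Plancherel's theorem. With $\ell^pL^2$ defined in the same way as $\ell^pH^2$, we obtain
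\[
\|\kappa^{-\alpha}\hat\varphi\|_{L^2}\lesssim\|\varphi\|_{L^1_tL^2\cap L^2_tL^2}\lesssim\|\varphi\|_{\ell^1L^2},\qquad
\|\varphi\|_{\ell^pL^2}\lesssim\|\varphi\|_{L^p_tL^2+L^2_tL^2}\lesssim\|\kappa^{\alpha'}\hat\varphi\|_{L^2}.
\]
Apply the first estimate to $(1-\pa_t^2-\Delta_{S^2})f$, and the second to $\pa_t^j(1-\Delta_{S^2})^{1-j/2}f$ for $j=0,1,2$. This proves the lemma, and with it Theorem \ref{T1}.

\section{Restatement and proof of Theorem \ref{T2}}

\subsection{Restatement}

For functions on $[0,\infty)\times\Sigma$, the sum in the $\ell^pH^2$ norm is taken over $n\ge0$.

\begin{thm}\label{T4}
Let $0\le a\le1$, $p>1+\sqrt2$ and $R_0>1$, and assume \eqref{Fp}. Put $\bar p=\min(p,3)$. There is $\ep_0>0$ with the following property. If $u_0,u_1$ vanish for $r\ge R_0$ and
\[
\|u_0\|_{H^3(\Sigma)}+\|u_1\|_{H^2(\Sigma)}=\ep\le\ep_0,
\]
then \eqref{main} has a unique solution $u\in C([0,\infty);H^3(\Sigma))\cap C^1([0,\infty);H^2(\Sigma))$. It satisfies
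\[
\|u\|_X:=\sup_{r\ge1}\,r\|u(r)\|_{\ell^{\bar p}H^2}\lesssim\ep .
\]
In particular $|u|\lesssim\ep/r$, and $\sup_{S^2}|u(t^*,r,\cdot)|\to0$ as $t^*\to\infty$ for each $r\ge1$.
\end{thm}

\subsection{Preparation}

The inequality $3-\bar p<1-1/\bar p$ is equivalent to $\bar p>1+\sqrt2$. Since $1+\sqrt2>12/5$, we also have $7/12<1-1/\bar p$. So we can fix $\gamma$ with
\[
\max\{7/12,\ 3-\bar p\}<\gamma<1-1/\bar p .
\]
Let $\|F\|_{\mathcal N}$ denote the right side of \eqref{lin}.

\begin{lemma}\label{LN}
We have $|v|\lesssim\|v\|_X/r$. If $\|v\|_X$ is small, then $\|F_p(v)\|_{\mathcal N}\lesssim\|v\|_X^{\bar p}$.
\end{lemma}

\begin{proof}
The set $D_n=[n,n+1]\times S^2$ is three-dimensional, so $H^2(D_n)\subset L^\infty\cap W^{1,4}$. This gives the first claim. Condition \eqref{Fp} also holds with $\bar p>2$ in place of $p$. With $\nabla$ the gradient on $D_n$,
\[
|F_p(v)|+|\nabla F_p(v)|+|\nabla^2F_p(v)|\lesssim|v|^{\bar p-1}\big(|v|+|\nabla v|+|\nabla^2v|\big)+|v|^{\bar p-2}|\nabla v|^2 .
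\]
Hence $\|F_p(v)\|_{H^2(D_n)}\lesssim\|v\|^{\bar p}_{H^2(D_n)}$. Summing over $n$, we get
\[
\|F_p(v)\|_{\mathcal N}\lesssim\|v\|_X^{\bar p}\int_1^\infty\Theta_\gamma(r-1)\,r^{2-\bar p}\,dr .
\]
The integral converges because $\gamma>3-\bar p$.
\end{proof}

\subsection{Proof of Theorem \ref{T4}}

We have $\|F_p(u)\|_{H^2(\Sigma)}\lesssim\|u\|_{H^2(\Sigma)}$ when $|u|\le1$. So \eqref{energy} gives a unique local solution $u_{\rm loc}$ in the stated class, and it can be continued as long as $|u_{\rm loc}|\le1$. For small $\ep$ it exists on $0\le t^*\le2$. There it has bounded support and, by the equation, norm $O(\ep)$ in $H^3([0,2]\times\Sigma)$.

Let $\chi(t^*)$ be smooth, equal to $0$ for $t^*\le1/2$ and to $1$ for $t^*\ge1$. Put
\[
u_*=(1-\chi)u_{\rm loc},\qquad F_*=[\square_\g,\chi]u_{\rm loc}.
\]
The trace inequality in $r$ gives $\|u_*\|_X\lesssim\ep$. The function $F_*$ has compact support and is $O(\ep)$ in the space-time $H^2$ norm. Since $\Theta_\gamma$ is square integrable near $0$, the Cauchy--Schwarz inequality gives $\|F_*\|_{\mathcal N}\lesssim\ep$.

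Let $v_0=0$, and let $v_{j+1}$ be the forward solution of
\[
\square_\g v_{j+1}=\chi F_p(u_*+v_j)+F_* .
\]
By Theorem \ref{T1} and Lemma \ref{LN}, as long as $\|v_j\|_X$ is small,
\[
\|v_{j+1}\|_X\le C_2\ep+C_2(\ep+\|v_j\|_X)^{\bar p}.
\]
For small $\ep_0$, induction yields $\|v_j\|_X\le2C_2\ep$ for all $j$. In particular $|u_*+v_j|\lesssim\ep$. Then \eqref{energy} gives, for $t^*\le T$,
\[
\|(v_{j+1}-v_j)[t^*]\|_1\le C_T\int_0^{t^*}\|(v_j-v_{j-1})[\sigma]\|_1\,d\sigma .
\]
So $v_j$ converges in the energy norm on every bounded time interval. The limit $v$ solves $\square_\g v=\chi F_p(u_*+v)+F_*$, and $\|v\|_X\le2C_2\ep$ by lower semicontinuity.

On $0\le t^*\le2$ the function $\chi u_{\rm loc}$ solves the same problem. Bounded solutions of finite energy are unique, by \eqref{energy} and Gronwall's inequality, so $v=\chi u_{\rm loc}$ there. Consequently $u=u_*+v$ is a global finite energy solution of \eqref{main}, with $\|u\|_X\lesssim\ep$ and $|u|\lesssim\ep$.

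By the same uniqueness, $u$ agrees with the $H^3$ solution for as long as the latter exists. The $H^3$ solution therefore stays small in $L^\infty$, and so it is global. The last assertion of the theorem holds because $\|u(r)\|_{H^2(D_n)}\to0$ as $n\to\infty$.

\subsection{Sharpness of the exponent}\label{s:blow}

We use the test function method of \cite{YZ,ISW}; compare \cite{LW}.

\begin{prop}\label{blow}
Let $2\le p<1+\sqrt2$ and $F_p(u)=-|u|^p$. Take $u_0=0$ and $u_1=\ep\psi$, where $0\le\psi\in C_c^\infty(\{r>3\})$ and $\psi\not\equiv0$. For small $\ep$, the lifespan of the solution of \eqref{main} is at most $C\ep^{-p(p-1)/(1+2p-p^2)}$.
\end{prop}

\begin{proof}
Suppose the solution exists for $t^*\le T$, with $T\ge1$. Extended by zero to $\{t\ge0>t^*\}$, it solves the equation for $0\le t\le T$, $r>1$. Let $r_*=x+2\ln x-(1+a^2)/x$. Causal curves satisfy $|dr/dt|\le x\,\Xi^{-1/2}$, so $|r_*|\le t+C$ on the support of $u$. For an axisymmetric $\Phi$ which vanishes for $t\ge T$, with the measure $dt\,dx\,d\sigma_{S^2}$,
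\[
\iint\rho^2|u|^p\Phi+\ep\int_{t=0}\Xi\psi\Phi=\iint u\big(\Xi\pa_t^2-\pa_xx^2\pa_x-\Delta_{S^2}\big)\Phi .
\]
Let $\eta=\eta_0(t/T)^{2p'}$, where $0\le\eta_0\le1$ is smooth, equals $1$ on $[0,1/2]$ and vanishes on $[1,\infty)$. Put $I=\iint\rho^2|u|^p\eta$. Note that $\Xi\approx x^2+x^{-2}$. Taking $\Phi=\eta$ and using H\"older's inequality, we get
\[
I\lesssim T^{1-2p'}(T^3+T^{2p'-1})\lesssim T^{4-2p'} .
\]

Next take $m=0$ and $\om=i$, and let $S>0$ be the ground state of $\Lambda(i)$. Its eigenvalue satisfies $\la\ge-a^2$, so $\la-A^2>0$. Hence $R_H$ is positive, and $R_H\lesssim e^{r_*}/r$ by the asymptotics at the two ends. The function $e^{-t}R_HS$ solves the linear wave equation. Taking $\Phi=\eta e^{-t}R_HS$ and using H\"older's inequality again, we get
\[
\ep\lesssim I^{1/p}\,T^{-1}\,T^{(3-p')/p'},\qquad\text{that is,}\qquad I\gtrsim\ep^pT^{3-p}.
\]
The two bounds for $I$ give $\ep^p\lesssim T^{(p^2-2p-1)/(p-1)}$, which is the claim.
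\end{proof}

\end{document}
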